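# Gromoll–Grove meets Alexandrov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a diameter rigidity theorem for Alexandrov spaces whose iterated spaces of directions are spheres. It follows that the diameter sphere theorem can be pushed below $\pi/2$ with no upper curvature bound. A noncollapsed simply connected manifold with sectional curvature $\ge1$ and diameter at least $\pi/2-\varepsilon$ is a topological sphere or has the cohomology ring of a projective space.

## Introduction

Denote by $\mathrm{Alex}^n(1)$ the class of compact $n$-dimensional Alexandrov spaces with curvature $\ge 1$. Such a space is called *nice* if all its iterated spaces of directions are homeomorphic to spheres. A closed simply connected manifold has *rank one type* if it is homeomorphic to a sphere or has the integral cohomology ring of $\mathbb CP^m$, $\mathbb HP^m$ or $\mathbb OP^2$.

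**Main theorem.** *Given $n\ge2$ and $v>0$, there is $\varepsilon>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with universal cover $\tilde M$. If*
$$\sec M\ge1,\qquad \operatorname{diam}M\ge\tfrac\pi2-\varepsilon,\qquad \operatorname{vol}\tilde M\ge v,$$
*then $\tilde M$ has rank one type.*

It is deduced from the following statement.

**Rigidity theorem.** *A nice simply connected space $X\in\mathrm{Alex}^n(1)$ with $n\ge2$ and $\operatorname{diam}X\ge\pi/2$ has rank one type.*

A Riemannian manifold with $\sec\ge1$ and diameter $>\pi/2$ is a topological sphere [GS]. The case of diameter exactly $\pi/2$ was settled by Gromoll and Grove [GG] and by Wilking [Wi].

The results below $\pi/2$ that we know of assume an upper curvature bound. The closest is due to Durumeric [D], who extended Berger's theorem on almost $\frac14$-pinched manifolds [Be]. He obtained the same cohomological conclusion with $\varepsilon$ depending on the upper bound and, in odd dimensions, on the injectivity radius.

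Without an upper bound, the limit is only an Alexandrov space. The problem of describing such spaces of diameter $\pi/2$ is discussed by Rong and Wang [RW]. They treat spaces containing two convex sets at distance $\pi/2$ whose dimensions add up to $n-1$. The standard complex, quaternionic and octonionic projective spaces lie outside that case.

By [Pe11, ZZ], Alexandrov spaces satisfy the curvature-dimension condition of Lott, Villani and Sturm. The theorems above cannot be reached that way. Products of spheres carry noncollapsed metrics with $\operatorname{Ric}\ge n-1$ and diameter arbitrarily close to $\pi$ [O].

**About the proof.** The outline comes from [GG]. The space contains convex sets $A$ and $B$, each consisting of all points at distance $\ge\pi/2$ from the other.

Here is the simplest case. Suppose $X$ is Riemannian, $B=\{b\}$, and $A$ is a closed manifold of positive dimension. Let $U\subset\Sigma_b$ be the set of directions of geodesics to $A$. The endpoint map $U\to A$ is a bundle with compact fiber, so it is not null-homotopic. Up to homotopy, it extends over the sphere $\Sigma_b$. Therefore $U=\Sigma_b$, and $A$ is the base of a fibration of a sphere. This argument is due to Gromoll and Grove.

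In an Alexandrov space, $U\to A$ is merely a submetry, and its fibers may jump. We show that they do not jump in a nice space. The key point is that the tangent and normal directions to $A$ again form a pair of the same kind, now in the sphere $\Sigma_aX$ (Claim 2.3). By induction on dimension, this sphere is their join. It follows that sliding geodesics along spherical triangles preserves angles, which replaces parallel transport. Such triangles are also used in [Y, RW], and Proposition 3.1(d) overlaps with [RW, Theorem A].

**Remark.** One cannot conclude that $X$ is isometric to a symmetric space. Let $W$ be $\mathbb S^{2m-1}$ with any Riemannian metric of curvature $\ge1$ that is invariant under the Hopf action. Then $(\mathbb S^1*W)/\mathbb S^1$ is nice, has diameter $\ge\pi/2$, and is homeomorphic to $\mathbb CP^m$.

Some regularity assumption is also necessary, since every join has diameter $\ge\pi/2$.

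We have not been able to remove the volume bound from the main theorem.

## 1. Preliminaries

**Prerequisite.** We use the basic theory of Alexandrov spaces [BGP, Per] and gradient flows [Pe07]. Geodesics are minimizing, and $|x-y|$ denotes distance. A space in $\mathrm{Alex}^0(1)$ is one point or two points at distance $\pi$.

By Perelman's theorem, each point of an Alexandrov space has an open neighborhood homeomorphic to its tangent cone. Thus these spaces are ANRs, and nice spaces are topological manifolds.

We regard $X$ as the unit sphere of $\operatorname{Cone}X$ and write $\langle x,y\rangle=|x|\cdot|y|\cdot\cos\measuredangle(x,y)$. For $q\in X$, the function
$$\langle q,x\rangle=\lim_{t\to\infty}\big(t-|t\cdot q-x|\big)$$
is convex and 1-Lipschitz on $\operatorname{Cone}X$.

**What needs to be proved.** Let us deduce the main theorem from the rigidity theorem. If it fails, there are simply connected $n$-manifolds $M_i$, not of rank one type, with
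$$\sec M_i\ge1,\qquad \operatorname{vol}M_i\ge v,\qquad \liminf\operatorname{diam}M_i\ge\pi/2.$$
A subsequence converges without collapse to some $X\in\mathrm{Alex}^n(1)$.

By Kapovitch's theorem [K02], every noncollapsed limit of closed manifolds with a lower sectional curvature bound is nice. By Perelman's stability theorem [Per, K07], $X$ is homeomorphic to $M_i$ for large $i$. This contradicts the rigidity theorem.

**Convex sets.** A closed set $A\subset X\in\mathrm{Alex}^n(1)$ is *convex* if any two of its points at distance $<\pi$ are joined by a geodesic in $A$. A nonempty convex set is itself an Alexandrov space with curvature $\ge1$. The set $\Sigma_aA$ is convex in $\Sigma_aX$, and it is empty if $\dim A=0$.

Call $A$ *boundless* if it is a pair of antipodal points, or if it has positive dimension and empty boundary. If $\dim A\ge1$, then $A$ is boundless if and only if every $\Sigma_aA$ is boundless.

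We need three known facts.

**(1.1)** A nonempty convex set that is not boundless is contractible [Per]. A boundless space of dimension $\alpha$ has a mod 2 fundamental class [GP, Mi]. In particular, $\tilde H_\alpha(A;\mathbb Z_2)\ne0$, and every map $A\to A$ homotopic to the identity is onto. Thus a nonempty convex set is boundless if and only if it is not contractible.

**(1.2)** If $A$ is boundless and $|x-A|\ge\pi/2$, then $|x-a|=\pi/2$ for all $a\in A$. See [Y] or [RW, Lemma 1.3].

**(1.3)** Suppose equality holds in the hinge comparison for a nondegenerate hinge. Then the hinge, together with some geodesic joining its ends, bounds an isometrically embedded solid spherical triangle. See [GM] or [RW, Theorem 1.1].

**Topology.** A map is *$k$-connected* if its homotopy fibers are $(k-1)$-connected. Besides the Poincaré conjecture and West's theorem that a compact ANR has the homotopy type of a finite complex, we use the following results.

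**(1.4)** (Gleason [Gl].) The orbit map of a free action of a compact Lie group on a compact metrizable space is a principal bundle.

**(1.5)** (Browder [Br, Theorem 5.1].) Let a sphere fiber over $A$ with fiber $G$. Suppose both are connected, noncontractible, and of finite homotopy type. Then $G$ is homotopy equivalent to $\mathbb S^1$, $\mathbb S^3$ or $\mathbb S^7$.

**(1.6)** (Blakers–Massey [MV, Section 4.2].) Let $X$ be the double mapping cylinder of $A\leftarrow E\to B$, where the two maps are $l$- and $k$-connected. Then the map from $E$ to the homotopy pullback of $A\to X\leftarrow B$ is $(k+l-1)$-connected.

## 2. Dual pairs

Let $X\in\mathrm{Alex}^n(1)$. For $Q\subset X$, set
$$Q^*=\{x\in X:\ |x-q|\ge\tfrac\pi2\ \text{ for all } q\in Q\}.$$
By comparison, $Q^*$ is convex. Also $Q\subset Q^{**}$ and $Q^{***}=Q^*$.

Nonempty sets $A,B$ form a *dual pair* if $A=B^*$ and $B=A^*$. If $\operatorname{diam}X\ge\pi/2$, a dual pair exists: take $(\{p\}^*,\{p\}^{**})$ for a suitable point $p$.

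Suppose a short map $P$ of $\operatorname{Cone}X$ to itself fixes $\operatorname{Cone}Q$ pointwise. Then
$$\langle q,Px\rangle\ge\langle q,x\rangle\qquad\text{for all } q\in Q. \tag{$*$}$$
So $P$ maps the complement of $\operatorname{Cone}Q^*$ to itself. After radial projection, it gives a map
$$\bar P\colon X\setminus Q^*\to X\setminus Q^*$$
that fixes $Q$.

**2.1. Claim.** *Let $(A,B)$ be a dual pair. There is a homotopy $P_s$, $s\in[0,\infty]$, of short maps of $\operatorname{Cone}X$ fixing $\operatorname{Cone}A$, from the identity to a retraction onto $\operatorname{Cone}A$. In particular, $A$ is a deformation retract of $X\setminus B$.*

*Proof.* The function
$$u(x)=\max\Big\{0,\ \max_{b\in B}\langle b,x\rangle\Big\}$$
is convex and Lipschitz, and its zero set is $\operatorname{Cone}A$. Let $P_s$ be the gradient flow of $-u$. It is short and fixes the zero set.

Along a trajectory, $u$ tends to $0$, and the distance to each point of the zero set does not increase. Hence the trajectory converges to a point of that set. Since the maps are short, the convergence $P_s\to P_\infty$ is locally uniform.

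The maps $\bar P_s$ give the deformation retraction. ∎

**2.2. Claim.** *Let $(A,B)$ be a dual pair in a space homeomorphic to $\mathbb S^n$. If $A$ is boundless, then so is $B$, and*
$$\dim A+\dim B\ge n-1.$$

*Proof.* Let $\alpha=\dim A$. By Claim 2.1 and Alexander duality,
$$0\ne\tilde H_\alpha(A;\mathbb Z_2)=\tilde H_\alpha(X\setminus B;\mathbb Z_2)=\tilde H^{n-1-\alpha}(B;\mathbb Z_2).$$
Now apply (1.1). ∎

For a convex set $A$ and a point $a\in A$, define the set of *normal directions*
$$\nu_a=(\Sigma_aA)^*\subset\Sigma_aX.$$
If $\dim A=0$, then $\nu_a=\Sigma_aX$. By the first variation formula, a shortest geodesic from $A$ to any given point starts in a normal direction.

**2.3. Claim.** *Let $(A,B)$ be a dual pair with $\dim A\ge1$, and let $a\in A$ satisfy $|a-B|=\pi/2$. Then $(\nu_a^*,\nu_a)$ is a dual pair in $\Sigma_aX$, and the inclusion $\Sigma_aA\subset\nu_a^*$ is a homotopy equivalence. If $\Sigma_aA$ is boundless, then $\Sigma_aA=\nu_a^*$.*

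*Proof.* Put $\Sigma=\Sigma_aX$ and $D=\nu_a^*$. A shortest geodesic from $a$ to $B$ starts in a normal direction, so $\nu_a\neq\varnothing$. Thus $(D,\nu_a)$ is a dual pair.

Blow up $\operatorname{Cone}X$ at $a$. The limit is $\mathbb R\times T_aX$, and $\operatorname{Cone}A$ converges to $\mathbb R\times T_aA$.

The maps $P_s$ of Claim 2.1 are short and fix $a$. By the Arzelà–Ascoli theorem, along a subsequence of scales the family $\{P_s\}$ converges to a family $\mathcal F$ of short maps. This family is compact in the topology of locally uniform convergence. Being a limit of connected families, it is connected.

All members of $\mathcal F$ fix $\mathbb R\times T_aA$. Among them are the identity and a retraction onto $\mathbb R\times T_aA$.

A short map fixing the line $\mathbb R\times\{0\}$ preserves the $\mathbb R$-coordinate. So each $P\in\mathcal F$ restricts to a short map of $T_aX=\operatorname{Cone}\Sigma$ that fixes $T_aA$. By $(*)$, it gives a map
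$$\bar P\colon D\to\Sigma\setminus\nu_a,$$
which depends continuously on $P$.

Since $D$ is compact and the target is an ANR, all these maps are homotopic. Therefore the inclusion $D\to\Sigma\setminus\nu_a$ is homotopic to a retraction $r\colon D\to\Sigma_aA$.

By Claim 2.1, $D$ is a deformation retract of $\Sigma\setminus\nu_a$. Hence $r$, viewed as a map $D\to D$, is homotopic to the identity. This proves the homotopy equivalence.

If $\Sigma_aA$ is boundless, then $D$ is not contractible. By (1.1), $D$ is boundless and $r$ is onto. ∎

## 3. Geodesics between dual sets

Let $(A,B)$ be a dual pair with $A$ boundless. By (1.2),
$$|a-b|=\pi/2\qquad\text{for all } a\in A,\ b\in B.$$
Denote by $E$ the compact space of all geodesics from $A$ to $B$, with the uniform topology. They are normal to both sets.

Two geodesics in $E$ that make an angle $\psi$ at a common endpoint stay within distance $\psi$ of each other. It follows that the geodesics with a given endpoint $p$ are identified homeomorphically with a closed subset of $\nu_p$.

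**3.1. Proposition.** *Let $(A,B)$ be a dual pair in a nice space $X\in\mathrm{Alex}^n(1)$, and suppose $A$ is boundless. Then:*

*(a) $B$ is boundless or is a single point.*

*(b) For each $b\in B$, the set $\nu_b$ is homeomorphic to a sphere of dimension $n-1-\dim B$. Every direction in $\nu_b$ starts a geodesic of length $\pi/2$ that ends in $A$. The endpoint map $f_b\colon\nu_b\to A$ is a locally trivial bundle.*

*(c) $X$ is the double mapping cylinder of $A\leftarrow E\to B$, and both maps are locally trivial bundles.*

*(d) If $X$ is homeomorphic to a sphere, then $B$ is boundless and each $f_b$ is an isometry.*

*Proof.* Suppose one of the two sets is a pair of antipodal points. Then $X$ is the spherical suspension over the other set, which is isometric to a space of directions of $X$. All statements are then evident. This covers $n=1$.

So we may assume that both sets are connected and $\dim A\ge1$. We argue by induction on $n$.

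*First we construct a transport of geodesics along $A$.*

Fix $a\in A$. By Claims 2.3 and 2.2, $(\nu_a,\Sigma_aA)$ is a dual pair of boundless sets in the nice sphere $\Sigma_aX$. Applying (d) to this pair gives the following property.

> $(**)$ Let $e\in\Sigma_aA$ and $v_1,v_2\in\nu_a$. Then any geodesics $[ev_1]$ and $[ev_2]$ in $\Sigma_aX$ have length $\pi/2$ and make the angle $|v_1-v_2|$ at $e$.

Let $\sigma=[aa']\subset A$ be a geodesic of length $<\pi/2$ with initial direction $e$. Let $g\in E$ go from $a$ to $b$. The hinge formed by $g$ and $\sigma$ has a right angle, and $|a'-b|=\pi/2$. By (1.3), it spans a spherical triangle.

The third side $g'\in E$ goes from $a'$ to $b$. It stays within distance $|a-a'|$ of $g$, and it makes the angle $|a-a'|$ with $g$ at $b$.

Consider two such triangles over $\sigma$, with sides $g_i$ and $g_i'$ for $i=1,2$. Their apexes in $B$ may differ. Let $\psi$ be the angle between $g_1$ and $g_2$ at $a$, and let $\psi'$ be the angle between $g_1'$ and $g_2'$ at $a'$.

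Join $a$ to $g_i'(t)$ inside the $i$-th triangle. Both joining geodesics have the same length $\ell$ and make the same angle $\theta$ with $\sigma$, where
$$\sin\ell\cdot\sin\theta=\sin t.$$
Their directions lie on geodesics in $\Sigma_aX$ from $e$ to the directions of $g_i$. Let $\varphi$ be the angle between them. By $(**)$ and hinge comparison in $\Sigma_aX$,
$$\sin\tfrac\varphi2\le\sin\theta\cdot\sin\tfrac\psi2.$$
Hinge comparison in $X$ now gives
$$\sin\frac{|g_1'(t)-g_2'(t)|}2\le\sin\ell\cdot\sin\tfrac\varphi2\le\sin t\cdot\sin\tfrac\psi2.$$
Letting $t\to0$, we obtain $\psi'\le\psi$. Exchanging $a$ and $a'$ gives $\psi'=\psi$.

In particular, $g'$ is determined by $g$ and $\sigma$. We obtain a bijection
$$\tau_\sigma\colon g\mapsto g'$$
between the geodesics in $E$ starting at $a$ and those starting at $a'$. It preserves angles and endpoints in $B$.

*Next we show that the transport produces bundles.*

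Let $Q$ be either $B$ or a single point of $B$. Let $E^Q\subset E$ consist of the geodesics ending in $Q$. We claim that $E^Q\to A$ is locally trivial.

Denote its fiber over $a$ by $G_a$, and equip it with the angle metric at $a$. All these compact spaces are isometric, because $A$ is connected.

Fix $a_0\in A$. Let $\mathcal P$ be the set of all isometries from $G_{a_0}$ onto some $G_a$. Regard them as maps $G_{a_0}\to E$, with the uniform topology.

The space $\mathcal P$ is compact. Indeed, let $\phi_i\colon G_{a_0}\to G_{a_i}$ be isometries, and suppose $a_i\to a$. Composing with transport along $[a_ia]$ gives isometries onto $G_a$ within distance $|a_i-a|$ of $\phi_i$. A subsequence of these converges to an isometry onto $G_a$.

The compact group $\Gamma=\operatorname{Isom}G_{a_0}$ acts freely and continuously on $\mathcal P$, with quotient $A$. Choose closed normal subgroups
$$\Gamma=N_0\supset N_1\supset\cdots$$
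with trivial intersection such that each $\Gamma/N_j$ is a Lie group. By (1.4), each map $\mathcal P/N_{j+1}\to\mathcal P/N_j$ is a principal bundle.

If $V\subset A$ is open and contractible, its inclusion into $A$ lifts successively to all the spaces $\mathcal P/N_j$. In the inverse limit we obtain a continuous section $V\to\mathcal P$. Evaluation then gives a proper continuous bijection
$$V\times G_{a_0}\to E^Q|_V,$$
which is the required trivialization.

For $b\in B$, write $U_b=E^{\{b\}}$ and regard it as a subset of $\nu_b$. We have shown that the endpoint map $f_b\colon U_b\to A$ is a bundle with compact fiber. Denote that fiber by $G$.

*Now we show that the inclusion $U_b\to\nu_b$ is not null-homotopic.*

Let us first check that $f_b$ is not null-homotopic. Otherwise $G$ is homotopy equivalent to the homotopy fiber of a constant map, which is $U_b\times\Omega A$. Then the loop space $\Omega A$ is a homotopy retract of a compact space.

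Since $\Omega A$ has the homotopy type of a CW-complex, the retraction factors through a finite subcomplex. Hence $H_*(\Omega A;\mathbb Z_2)$ is finite-dimensional.

In particular, $\pi_1A$ is finite, so the universal cover $\tilde A$ is compact and boundless. Let $q$ be the top degree of $H_*(\Omega\tilde A;\mathbb Z_2)$. In the spectral sequence of the path fibration of $\tilde A$, the nonzero corner term
$$H_{\dim A}(\tilde A;\mathbb Z_2)\otimes H_q(\Omega\tilde A;\mathbb Z_2)$$
survives. This is impossible, since the path space is contractible.

It remains to extend $f_b$ over $\nu_b$ up to homotopy. Consider the gradient exponential map $\operatorname{gexp}_b\colon T_bX\to X$ [Pe07]. It is short and agrees with the exponential map along geodesics.

Under blow-up at $b$, this map converges to the identity of $T_bX$, while $B$ converges to $T_bB$. Therefore, for small $t>0$,
$$h(v)=\operatorname{gexp}_b(t\cdot v)$$
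maps $\nu_b$ into $X\setminus B$.

Let $r\colon X\setminus B\to A$ be the retraction from Claim 2.1. Sliding along the geodesics in $U_b$ gives a homotopy from $r\circ h|_{U_b}$ to $f_b$. Thus a null-homotopy of the inclusion $U_b\to\nu_b$ would give one of $f_b$.

*We can now prove (a), (b) and (c).*

If $B$ is a point, then $\nu_b=\Sigma_bX$ is a sphere.

Suppose $\dim B\ge1$. By the preceding step, $\nu_b$ is not contractible, so it is boundless. Apply Claim 2.3 to $(B,A)$, and then Claim 2.2 in $\Sigma_bX$. We find that $\nu_b^*$ is boundless and homotopy equivalent to $\Sigma_bB$.

Hence $\Sigma_bB$ is boundless for every $b$, which proves (a). Moreover, $\nu_b^*=\Sigma_bB$. By the induction hypothesis in $\Sigma_bX$, the set $\nu_b$ is homeomorphic to a sphere of dimension
$$(n-1)-1-\dim\Sigma_bB=n-1-\dim B.$$

The inclusion of a proper subset into a sphere is null-homotopic. Therefore $U_b=\nu_b$, and (b) follows.

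Let $x\in X\setminus B$, and let $b\in B$ be nearest to $x$. Then $|x-b|\le\pi/2$, and the direction of $[bx]$ lies in $\nu_b$. So $x$ lies on a geodesic from $E$.

This geodesic is unique if $x\notin A$, since geodesics do not branch. Thus $X$ is the double mapping cylinder of $A\leftarrow E\to B$.

We already know that $E\to A$ is a bundle. If $B$ is boundless, the same argument applies to $E\to B$. If $B$ is a point, there is nothing to prove. This gives (c).

*Finally, we prove (d).*

Suppose $X$ is a sphere. By Claim 2.2, $B$ is boundless and
$$k:=\dim\nu_b=n-1-\dim B\le\dim A.$$
Locally, the sphere $\nu_b$ is the product of $G$ with an open subset of $A$. Thus $k=\dim A$, and $G$ is locally path connected and contains no arcs. So $G$ is finite, and $f_b$ is a covering of the closed manifold $A$.

By (c) and excision, $(X,A)$ has the homology of a bundle over $B$ with fiber $(\mathbb D^{k+1},\mathbb S^k)$. Since $B$ is connected, $H_{k+1}(X,A)$ is generated by the fiber disc over $b$.

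As $0<k<n$, the boundary map $H_{k+1}(X,A)\to H_k(A)$ is onto. Hence
$$(f_b)_*\colon H_k(\nu_b)\to H_k(A)$$
is onto, with coefficients in either $\mathbb Z_2$ or $\mathbb Z$.

With coefficients in $\mathbb Z_2$, this shows that the covering has odd degree, so $A$ is orientable. With coefficients in $\mathbb Z$, it then shows that the degree is one.

Thus $f_b$ is bijective. It is short by hinge comparison. Transport along successive pieces of a geodesic in $A$ shows that its inverse is short as well. ∎

## 4. Proof of the main theorem

As explained in Section 1, it suffices to prove the rigidity theorem.

Let $X$ be nice and simply connected, with diameter $\ge\pi/2$. It is a closed orientable manifold. By the Poincaré conjecture, $X$ is homeomorphic to a sphere whenever it is a homology sphere. In particular, we may assume $n\ge4$.

Choose a dual pair $(A,B)$.

*First we dispose of the cases that give spheres.*

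Suppose neither set is boundless. Then both are contractible. By duality and Claim 2.1,
$$H^j(X,A)=H_{n-j}(X\setminus A)=H_{n-j}(B),$$
so $X$ is a homology sphere.

If either set is a pair of antipodal points, $X$ is the suspension over a sphere.

We may therefore assume that $A$ is boundless and both sets are connected. Proposition 3.1 applies. Put
$$k=n-1-\dim B,\qquad l=n-1-\dim A.$$
Then $k\ge\dim A\ge1$.

If $k=1$, then $\dim A=1$ and $\dim B=l=n-2\ge2$. In this case $B$ is boundless, and we exchange the two sets. So we may assume $k\ge2$.

The fiber $\mathbb S^k$ of $E\to B$ is simply connected. By van Kampen's theorem,
$$\pi_1A=\pi_1X=1.$$

Let $G$ be the space of geodesics from a point $a\in A$ to a point $b\in B$. We have a bundle
$$G\to\mathbb S^k\xrightarrow{\,f_b\,}A,$$
so $G$ is connected. It is a retract of an open subset of $\mathbb S^k$, and therefore a compact ANR.

Comparing the bundles $E\to B$ and $A\times B\to B$, we see that $G$ is also the homotopy fiber of $E\to A\times B$.

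Suppose $G$ is contractible. Then $X$ is homotopy equivalent to the join $A*B$, and $A$ is a homotopy sphere. The set $B$ cannot be a point, since $X$ is not contractible. Hence $B$ is boundless. The bundle $f_a\colon\nu_a\to B$ has the same fiber $G$, so $B$ is a homotopy sphere too. Thus $X$ is a sphere.

*In the remaining case we compute the homology of the loop space in low degrees.*

By (1.5), $G$ is homotopy equivalent to $\mathbb S^{d-1}$, where $d\in\{2,4,8\}$. The mod 2 Gysin sequence of $f_b$ gives $k=\dim A+d-1$. Consequently,
$$n=\dim A+\dim B+d,\qquad k+l=n+d-2\ge n.$$

The map $E\to B$ has fiber $\mathbb S^k$, so it is $k$-connected.

If $B$ is boundless, the fiber of $E\to A$ is $\nu_a\cong\mathbb S^l$. If $B$ is a point, this fiber is $G\simeq\mathbb S^{d-1}$, and $d-1=l$. In either case, $E\to A$ is $l$-connected.

By (1.6), the map from $E$ to the homotopy pullback of $A\to X\leftarrow B$ is $(n-1)$-connected. Taking homotopy fibers over $A\times B$, we obtain an $(n-1)$-connected map
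$$G\to\Omega X.$$
Since $d<n$, it follows that
$$H^q(\Omega X;\mathbb Z)\cong H^q(\mathbb S^{d-1};\mathbb Z)\qquad\text{for } q\le n-1.$$

*Now we read off the cohomology ring.*

Consider the cohomology spectral sequence of the path fibration of $X$. For $0<j\le n$, the group $H^j(X;\mathbb Z)$ must be killed by differentials coming from rows of degree at most $n-1$.

Apart from the base row, the only nonzero row in this range has degree $d-1$. Its differential is, up to sign, multiplication by a class $x\in H^d(X;\mathbb Z)$. Hence
$$H^j(X;\mathbb Z)=x\cdot H^{j-d}(X;\mathbb Z)\qquad\text{for } 0<j\le n.$$
So $x$ generates the cohomology ring.

Since $H^n(X;\mathbb Z)=\mathbb Z$, we have $n=md$, and $x^m$ has infinite order. So do all lower powers of $x$. Therefore
$$H^*(X;\mathbb Z)=\mathbb Z[x]/(x^{m+1}),\qquad \deg x=d,\quad m\ge2.$$

For $d=2$ and $d=4$, this is the cohomology ring of $\mathbb CP^m$ and $\mathbb HP^m$, respectively.

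For $d=8$, we have $H^{20}(X;\mathbb Z_3)=0$. The mod 3 Steenrod powers then give
$$x^3=P^4x=P^1P^3x=0\quad\text{in } H^{24}(X;\mathbb Z_3).$$
Hence $m=2$, and $X$ has the cohomology ring of $\mathbb OP^2$. ∎
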